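\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pn}{\mathbb{CP}^n}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title{\textbf{A Nirenberg problem for the complex Monge--Amp\`ere equation: compactness and existence}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a priori estimates for all solutions of $(\omega+\ddb\vp)^n=cKe^{-\gamma\vp}\omega^n$ on a compact K\"ahler manifold, for every smooth positive $K$ and every $\gamma\ge0$ below the Moser--Trudinger threshold. On a K\"ahler--Einstein Fano manifold, at $\gamma=1$, the $L^\infty$ estimate holds modulo automorphisms. On $\Pn$ we deduce an index formula and existence results for functions $K$ with a finite symmetry, which need not be close to a constant.
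\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\ge1$. Let $\mathcal H$ be the set of $\vp\in C^\infty(X)$ with $\omega_\vp=\omega+\ddb\vp>0$, and put $\MA(\vp)=\omega_\vp^n/\int_X\omega^n$ and $\mu=\MA(0)$. Given a smooth function $K>0$ and a constant $\gamma\ge0$, we consider
\begin{equation}\label{main}
\MA(\vp)=\frac{Ke^{-\gamma\vp}\mu}{\int_XKe^{-\gamma\vp}\ud\mu},\qquad\vp\in\mathcal H.
\end{equation}
Solutions that differ by a constant are identified. The equation goes back to Aubin \cite{Au84}, and is equivalent to
\[
\Ric\omega_\vp=\gamma\omega_\vp+\theta,\qquad\theta=\Ric\omega-\gamma\omega-\ddb\log K.
\]
The case of main interest here is
\begin{equation}\label{proj}
X=\Pn,\qquad\omega=(n+1)\,\ddb\log|z|^2,\qquad\gamma=1.
\end{equation}
For $n=1$ this is Nirenberg's problem of prescribing a positive Gauss curvature on $\mathbb S^2$. The obstruction of Kazdan and Warner \cite{KW} persists for all $n$: solutions satisfy
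\begin{equation}\label{KW}
\int_{\Pn}\xi(\log K)\,\MA(\vp)=0\quad\mbox{for every holomorphic vector field }\xi.
\end{equation}
The short proof is recalled in Appendix \ref{app}.

Let
\[
E(\vp)=\frac1{(n+1)\int_X\omega^n}\sum_{j=0}^n\int_X\vp\,\omega_\vp^j\wedge\omega^{n-j}
\]
be the Monge--Amp\`ere energy, and let
\[
\delta(\omega)=\sup\Big\{\lambda>0:\ \sup_{\vp\in\mathcal H}\int_Xe^{-\lambda(\vp-E(\vp))}\ud\mu<\infty\Big\}
\]
be the Moser--Trudinger threshold. Zhang \cite{Zh} identified $\delta(\omega)$ with the algebraic $\delta$-invariant when $[\omega]$ is the class of an ample line bundle. For $\gamma<\delta(\omega)$, a solution of \eqref{main} is obtained by minimization; see \cite{Bm,Zh}. Degree theory, however, requires a bound for every solution, minimizing or not.

Throughout the paper $\alpha\in(0,1)$ is fixed. The degree of \eqref{main} means the Leray--Schauder degree described in (A6) of Appendix \ref{app}.

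\begin{thm}\label{sub}
Let $0<\gamma_0<\delta(\omega)$. There is a constant $C$, depending only on $X,\omega,\gamma_0,\alpha$ and an upper bound for $\|\log K\|_{C^\alpha}$, such that every solution of \eqref{main} with $0\le\gamma\le\gamma_0$ satisfies
\[
\sup_X\vp-\inf_X\vp\le C.
\]
For each such $\gamma$ the set of solutions is compact in $C^\infty$, and its total degree is $1$.
\end{thm}

\begin{thm}\label{crit}
Suppose that $\Ric\omega=\omega$ and $\gamma=1$. There is a constant $C$, depending only on $X,\omega,\alpha$ and an upper bound for $\|\log K\|_{C^\alpha}$, with the following property. For every solution $\vp$ of \eqref{main} there are $g\in\operatorname{Aut}_0(X)$ and $\psi\in\mathcal H$ such that
\[
g^*\omega_\vp=\omega_\psi,\qquad|\psi|\le C,\qquad C^{-1}\mu\le\MA(\psi)\le C\mu.
\]
\end{thm}

For $n=1$, estimates of this kind come from the blow up analysis of Brezis and Merle \cite{BM}, Li and Shafrir \cite{LS}, and Chang, Gursky and Yang \cite{CGY}. For $n\ge2$, Theorem \ref{sub} is classical when $\gamma_0$ is less than Tian's $\alpha$-invariant \cite{Ti,Ko}. It is also known when $\theta\ge0$, because then every solution is a minimizer \cite{BaM,Be15}. To our knowledge, neither theorem was known for general $K$ when $n\ge2$. In the case \eqref{proj}, the $\alpha$-invariant is $1/(n+1)$ while $\delta(\omega)=1$, and the condition $\theta\ge0$ forces $K$ to be constant. The solutions for $K\equiv1$ show that Theorem \ref{sub} fails at $\gamma_0=\delta(\omega)$, and that $g$ cannot be omitted from Theorem \ref{crit}.

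We now turn to existence in the case \eqref{proj}. We regard $K$ as a function on $\C^{n+1}\setminus\{0\}$, homogeneous of degree zero. Fix an integer $m\ge3$, and let $\Gamma$ be the finite group of diagonal matrices whose diagonal entries are $m$-th roots of unity. For a nonempty $J\subset\{0,\dots,n\}$, set
\[
L_J=\{[z]\in\Pn:\ z_j=0\mbox{ for }j\notin J\}.
\]
Also set
\[
D_j=\operatorname{Re}\Big(z_j\frac{\partial}{\partial z_j}\Big),\qquad
\kappa_j=|z|^2\frac{\partial^2K}{\partial z_j\partial\bar z_j}\quad\mbox{on }\{z_j=0\}.
\]

\begin{defn}
We say that $K$ is monotone on $L_J$ if some real linear combination of the functions $D_jK$, $j\in J$, is nonnegative and not identically zero on $L_J$. We say that $K$ is nondegenerate if, for every nonempty $J\subsetneq\{0,\dots,n\}$, either $K$ is monotone on $L_J$, or none of the functions $\kappa_j$, $j\notin J$, has a zero on $L_J$.
\end{defn}

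Write $J\prec I$ if $\emptyset\ne J\subsetneq I$, $K$ is not monotone on $L_J$, and $\kappa_j<0$ on $L_J$ for all $j\in I\setminus J$. Define
\[
\Ind(K)=1+\sum_{k=1}^n(-1)^k\,\#\big\{(J_1,\dots,J_k):\ J_k\prec\dots\prec J_1\prec\{0,\dots,n\}\big\}.
\]

\begin{thm}\label{exist}
In the case \eqref{proj}, let $K$ be smooth, positive, $\Gamma$-invariant and nondegenerate. Then the $\Gamma$-invariant solutions of \eqref{main} form a compact set in $C^\infty$, and their total degree, computed in the space of $\Gamma$-invariant functions, is $\Ind(K)$. In particular, \eqref{main} has a solution if $\Ind(K)\ne0$.
\end{thm}

\begin{cor}\label{signs}
In the case \eqref{proj}, let $K$ be smooth, positive and $\Gamma$-invariant, and suppose that for each $j$ the function $\kappa_j$ has no zero on $\{z_j=0\}$. If $\kappa_0,\dots,\kappa_n$ all have the same sign, then \eqref{main} has a solution. For every other pattern of signs there is such a $K$ for which \eqref{main} has no solution.
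\end{cor}

For $n=1$, $\Ind(K)$ is $1$ minus the number of poles at which $\Delta K<0$, and Corollary \ref{signs} is the criterion that Xu and Yang \cite{XY} obtained for rotationally symmetric $K$. Existence on $\mathbb S^2$ under a symmetry assumption was first proved by Moser \cite{Mo}, and the index count without symmetry is due to Chang and Yang \cite{CY}. When $n\ge2$, Theorem \ref{crit} allows solutions to concentrate along linear subspaces of any dimension less than $n$, which is why chains of subspaces appear in $\Ind(K)$. The symmetry reduces the relevant subspaces to finitely many. We do not obtain an index formula without it.

Theorems \ref{sub} and \ref{crit} are proved in Section \ref{sec2}, by means of an energy inequality valid for all solutions and all $\gamma>0$. Theorem \ref{exist} and Corollary \ref{signs} are proved in Section \ref{sec3}. The known results that we use are stated as (A1)--(A7) in Appendix \ref{app}.

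\section{Proof of Theorems \ref{sub} and \ref{crit}}\label{sec2}

The main step is to show that solutions satisfy a Moser--Trudinger inequality in the reverse direction.

\begin{prop}\label{energy}
Let $\gamma_0>0$ be arbitrary. Every solution of \eqref{main} with $0<\gamma\le\gamma_0$ satisfies
\begin{equation}\label{reverse}
-\gamma E(\vp)\le\log\int_Xe^{-\gamma\vp}\ud\mu+C,
\end{equation}
where $C$ depends only on $X,\omega,\gamma_0,\alpha$ and an upper bound for $\|\log K\|_{C^\alpha}$.
\end{prop}

For $n=1$, the sup\,+\,inf inequality of Brezis, Li and Shafrir \cite{BLS} plays a similar role. We first derive the two theorems.

\begin{proof}[Proof of Theorem \ref{sub}]
Normalize $\sup\vp=0$. Then $E(\vp)\le0$ and $\MA(\vp)\le Ce^{-\gamma\vp}\mu$. By (A3) there is $\beta\in(0,\gamma_0)$ such that $\int e^{-2\beta\vp}\ud\mu\le C$. If $\gamma\le\beta$, the estimate follows from (A4).

Suppose that $\beta\le\gamma\le\gamma_0$. Fix $\lambda\in(\gamma_0,\delta(\omega))$ and write $\gamma=(1-s)\beta+s\lambda$, so that $1-s\ge(\lambda-\gamma_0)/\lambda$. H\"older's inequality and the definition of $\delta(\omega)$ give
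\[
\log\int_Xe^{-\gamma\vp}\ud\mu\le C-s\lambda E(\vp).
\]
Together with \eqref{reverse}, this yields $-(1-s)\beta E(\vp)\le C$. Hence $E(\vp)\ge-C$, and (A3) and (A4) give $|\vp|\le C$.

Compactness now follows from (A6). The degree does not depend on $\gamma\in[0,\gamma_0]$. It equals $1$ at $\gamma=0$, where the map $T$ of (A6) is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By \eqref{main} and \eqref{reverse}, the K-energy in (A5) satisfies
\[
\mathcal M(\vp)=\int_X\log K\,\MA(\vp)-\log\int_XKe^{-\vp}\ud\mu-E(\vp)\le C.
\]
So by (A5) there is $g\in\operatorname{Aut}_0(X)$ with $g^*\omega_\vp=\omega_\psi$, $\sup\psi=0$ and $E(\psi)\ge-C$. We have $\Ric\omega_\psi=\omega_\psi-\ddb\log(K\circ g)$, so $\psi$ solves \eqref{main} with $K\circ g$ in place of $K$. Therefore
\[
\MA(\psi)\le\frac{\max K}{\min K}\,e^{-\psi}\mu.
\]
By (A3) and (A4), $|\psi|\le C$. The equation for $\psi$ then bounds $\MA(\psi)$ from both sides.
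\end{proof}

When $\theta\ge0$, Proposition \ref{energy} follows from the concavity of $\log\int Ke^{-\gamma\vp_t}\ud\mu$ along geodesics \cite{Be15}. For general $K$ that argument does not apply. But only the derivative at one endpoint of the geodesic is needed, and this derivative can be estimated on coordinate balls. We do so by following the norm of a fixed linear functional on a family of Bergman spaces, a device used by Berndtsson and Lempert \cite{BL} for the extension problem.

Let $B$ be the unit ball of $\C^n$, let $\mathrm dz$ be Lebesgue measure, and set
\[
b(z)=c_n(1-|z|^2)_+^{n+1},\qquad b_r(z)=r^{-2n}b(z/r),
\]
where $c_n$ is chosen so that $\int b\ud z=1$.

\begin{lem}\label{local}
Let $u_t(z)$ be a $C^1$ function on $[0,1]\times\overline B$ such that $(\tau,z)\mapsto u_{\operatorname{Re}\tau}(z)$ is plurisubharmonic on $\{0<\operatorname{Re}\tau<1\}\times B$, and suppose that $u_0\le A$. Put
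\[
N=\int_Be^{-u_1}b\ud z,\qquad W=\int_Be^{-u_1}\ud z,\qquad\dot u=\partial_tu_t|_{t=1}.
\]
Then
\[
-\int_B\dot u\,e^{-u_1}b\ud z\le N\log\frac{c_n^2e^AW^2}{N}.
\]
\end{lem}

\begin{proof}
Let $H_t$ be the space of holomorphic functions on $B$ with finite norm
\[
\|h\|_t^2=\int_B|h|^2e^{-u_t}b\ud z.
\]
These norms are equivalent and depend continuously on $t$. Consider the functional
\[
\ell(h)=\int_Bhe^{-u_1}b\ud z,
\]
and let $q(t)$ be the logarithm of its squared norm on $H_t$. The weight $u_{\operatorname{Re}\tau}-\log b$ is plurisubharmonic. By the Cauchy--Schwarz inequality, $\ell$ is the limit in norm of the functionals obtained by integrating over $\{|z|\le R\}$, as $R\to1$. Hence (A2) shows that $q$ is convex on $[0,1]$.

Since $\ell$ is the inner product of $H_1$ with the function $1$, we have $q(1)=\log N$. Testing with $h=1$ gives
\[
q(t)\ge2\log N-\log N_t,\qquad N_t=\int_Be^{-u_t}b\ud z.
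\]
The reproducing kernel for the weight $b$ is $(1-\langle z,w\rangle)^{-2n-2}$. Therefore
\[
|h(z)|\,b(z)\le c_n\Big(\int_B|h|^2b\ud z\Big)^{1/2}\le c_ne^{A/2}\|h\|_0,
\]
and so $q(0)\le\log(c_n^2e^AW^2)$. The inequality $q(t)\le(1-t)q(0)+tq(1)$ now gives
\[
\frac{\log N-\log N_t}{1-t}\le q(0)-\log N\le\log\frac{c_n^2e^AW^2}{N}.
\]
The lemma follows on letting $t\to1$.
\end{proof}

Next we write $K$ as a positive superposition of the weights $b_r$. Choose finitely many holomorphic charts, indexed by $p$, each with image $B(0,3)$. Choose a partition of unity $\chi_p$, with $\chi_p$ supported in $B(0,1)$ of the $p$-th chart. In that chart write
\[
\omega=\ddb\rho_p,\qquad e^{\gamma\rho_p}\mu=h_p\ud z.
\]
For $0<r\le1$ define
\[
S_rf=\sum_ph_p^{-1}\big((\chi_ph_pf)*b_r\big),
\]
each convolution being taken in its own chart. Uniformly in $r\le1$ and $\gamma\le\gamma_0$,
\begin{equation}\label{moll}
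\|S_rf\|_{C^\alpha}\le C\|f\|_{C^\alpha},\qquad\|S_rf-f\|_\infty\le Cr^\alpha\|f\|_{C^\alpha}.
\end{equation}

\begin{lem}\label{decomp}
There are $r\in(0,1)$ and $C$, with the same dependence as the constant in Proposition \ref{energy}, and continuous functions $f_j$ such that
\[
K=\sum_{j=0}^\infty S_{r^{j+1}}f_j\quad\mbox{uniformly on }X,\qquad0\le f_j\le C2^{-j}.
\]
\end{lem}

\begin{proof}
Let $\varepsilon_j=2^{-j}\min K$. Set
\[
f_0=K-\varepsilon_1,\qquad f_{j+1}=f_j-S_{r^{j+1}}f_j+\varepsilon_{j+2}.
\]
By the first inequality in \eqref{moll}, $\|f_j\|_{C^\alpha}\le C^{j+1}$ with $C$ independent of $r$. By the second, we can fix $r$ so small that $\|f_j-S_{r^{j+1}}f_j\|_\infty\le\varepsilon_{j+2}$ for all $j$. Then $0\le f_{j+1}\le\varepsilon_{j+1}$, and by induction
\[
K-\sum_{k=0}^jS_{r^{k+1}}f_k=f_{j+1}+\varepsilon_{j+2}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
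Let $\vp_t$ be the geodesic from $\vp_0=0$ to $\vp_1=\vp$ given by (A1). Put $\dot\vp=\partial_t\vp_t|_{t=1}$ and $Z=\int_Xe^{-\gamma\vp}\ud\mu$. By (A1),
\[
-(1-t)E(\vp)=E(\vp_t)-E(\vp)\le\int_X(\vp_t-\vp)\MA(\vp).
\]
Dividing by $1-t$ and letting $t\to1$, we get
\begin{equation}\label{endpoint}
-E(\vp)\le-\int_X\dot\vp\,\MA(\vp).
\end{equation}

In the $p$-th chart let $u_t=\gamma(\rho_p+\vp_t)$. Then $|u_0|\le C$ on $B(0,2)$. For $y\in B(0,1)$ and $0<r\le1$ put
\[
N(y)=\int e^{-u_1}b_r(z-y)\ud z,\qquad W(y)=r^{-2n}\int_{B(y,r)}e^{-u_1}\ud z.
\]
These quantities satisfy
\[
N(y)\le c_nW(y),\qquad W(y)\le Cr^{-2n}Z,\qquad\int_{B(0,1)}W(y)\ud y\le CZ.
\]
We apply Lemma \ref{local} on $B(y,r)$, after rescaling. Since $N\log(W/N)\le W$, we obtain
\[
\begin{split}
-\gamma\int\dot\vp\,e^{-u_1}b_r(z-y)\ud z&\le N(y)\log\big(CW(y)\big)+W(y)\\
&\le N(y)\log Z+C(1+|\log r|)W(y).
\end{split}
\]
Let $f\ge0$ be continuous. We multiply by $(\chi_ph_pf)(y)$, integrate in $y$ and sum over $p$. As $e^{-u_1}\ud z=h_p^{-1}e^{-\gamma\vp}\mu$, the result is
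\[
-\gamma\int_X\dot\vp\,(S_rf)e^{-\gamma\vp}\ud\mu\le\log Z\int_X(S_rf)e^{-\gamma\vp}\ud\mu+C(1+|\log r|)\|f\|_\infty Z.
\]
We apply this to each term of the series in Lemma \ref{decomp}. Because $\sum(j+1)2^{-j}<\infty$, summation gives
\[
-\gamma\int_X\dot\vp\,Ke^{-\gamma\vp}\ud\mu\le\log Z\int_XKe^{-\gamma\vp}\ud\mu+CZ.
\]
Finally we divide by $\int_XKe^{-\gamma\vp}\ud\mu\ge Z\min K$. In view of \eqref{main} and \eqref{endpoint}, this proves \eqref{reverse}.
\end{proof}

\section{Proof of Theorem \ref{exist}}\label{sec3}

In this section we are in the case \eqref{proj}, $K$ is as in Theorem \ref{exist}, and $f=\log K$. We deform $K$ towards a constant and reduce the degree to that of a map in finite dimensions. This is the scheme used on spheres in \cite{CGY,Li,JLX}.

For nonempty $J\subset\{0,\dots,n\}$, let $\Sigma_J$ be the open simplex
\[
\Sigma_J=\Big\{a\in\R^{n+1}:\ \sum_ja_j=1,\ a_j>0\mbox{ for }j\in J,\ a_j=0\mbox{ for }j\notin J\Big\},
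\]
and let $\Sigma=\Sigma_{\{0,\dots,n\}}$. For $a\in\overline\Sigma$, let $\mu_a$ be the image of $\mu$ under the map
\[
[z]\mapsto[\sqrt{a_0}\,z_0:\dots:\sqrt{a_n}\,z_n],
\]
which is defined almost everywhere. The measure $\mu_a$ depends weakly continuously on $a$, and its support is $L_J$ when $a\in\Sigma_J$. For $a\in\Sigma$,
\[
\mu_a=\MA(\phi_a)=\frac{e^{-\phi_a}\mu}{\int e^{-\phi_a}\ud\mu},\qquad\phi_a=(n+1)\log\frac{\sum_j|z_j|^2/a_j}{|z|^2}.
\]
Define a continuous map $F=(F_0,\dots,F_n)$ on $\overline\Sigma$ by
\[
F_j(a)=\int_{\Pn}D_jf\ud\mu_a.
\]
By homogeneity $\sum_jF_j=0$, and $F_j(a)=0$ when $a_j=0$. Thus $F$ is a vector field tangent to every $\Sigma_J$. Lemma \ref{interior} below shows that its zeros in $\Sigma_J$ form a compact set. Let $d(J)$ be the Brouwer degree of $-F|_{\Sigma_J}$ on a relatively compact open neighborhood of that set in $\Sigma_J$, with $d(J)=1$ if $\Sigma_J$ is a point.

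\begin{prop}\label{reduction}
The $\Gamma$-invariant solutions of \eqref{main} form a compact set in $C^\infty$, and their total degree is $d(\{0,\dots,n\})$.
\end{prop}

\begin{prop}\label{recursion}
For every nonempty $I\subset\{0,\dots,n\}$,
\[
d(I)=1-\sum_{J\prec I}d(J).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{exist}]
Iterating Proposition \ref{recursion} gives $d(\{0,\dots,n\})=\Ind(K)$. The theorem then follows from Proposition \ref{reduction}.
\end{proof}

Both propositions depend on the next two lemmas. These apply to any measure comparable to $\mu_a$, which is exactly the information supplied by Theorem \ref{crit}.

\begin{lem}\label{sign}
Suppose that $j\notin J$ and that $\kappa_j$ has no zero on $L_J$. Let $a^{(k)}\in\overline\Sigma$ converge to a point $\bar a\in\Sigma_J$, with $a_j^{(k)}>0$. Let $\nu_k$ be measures with $\Lambda^{-1}\mu_{a^{(k)}}\le\nu_k\le\Lambda\mu_{a^{(k)}}$ for a fixed $\Lambda$. Then for large $k$ the integral $\int D_jf\ud\nu_k$ is nonzero and has the sign of $\kappa_j|_{L_J}$.
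\end{lem}

\begin{proof}
Put $x_i=|z_i|^2/|z|^2$. Since $m\ge3$, the Taylor expansion of $f$ in $z_j$ at $z_j=0$ contains none of the terms $z_j,\bar z_j,z_j^2,\bar z_j^2$. Near $\{z_j=0\}$ we therefore have
\[
D_jf=\frac{\kappa_j}{K}\,x_j+O(x_j^{3/2}),
\]
where $\kappa_j/K$ is evaluated at the point obtained by setting $z_j=0$. Let $\pm$ denote the sign of $\kappa_j$ on $L_J$. It follows that for some $c,C>0$,
\[
\pm D_jf\ge cx_j-Cx_j\sum_{i\notin J}x_i\quad\mbox{on }\Pn.
\]
Writing $a=a^{(k)}$, it is enough to prove that
\begin{equation}\label{small}
\int x_ix_j\ud\mu_a=o\Big(\int x_j\ud\mu_a\Big)\quad\mbox{for all }i\notin J,\mbox{ including }i=j.
\end{equation}

Under $\mu_a$, the vector $(x_l)$ has the law of $(a_lY_l/S)$, where the $Y_l$ are independent standard exponential variables and $S=\sum a_lY_l$. Let $P(t)=\prod_l(1+a_lt)^{-1}$. From $S^{-1}=\int_0^\infty e^{-tS}\ud t$ and $S^{-2}=\int_0^\infty te^{-tS}\ud t$ we get
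\[
\frac1{a_j}\int x_j\ud\mu_a=\int_0^\infty\frac{P(t)}{1+a_jt}\ud t,\qquad
\frac1{a_j}\int x_ix_j\ud\mu_a\le2\int_0^\infty\frac{a_it}{1+a_it}P(t)\ud t.
\]
By Fatou's lemma, the first expression has lower limit at least $\int_0^\infty\prod_{l\in J}(1+\bar a_lt)^{-1}\ud t$. This is positive, and it is infinite if $|J|=1$.

If $|J|\ge2$, then $P(t)\le C(1+t)^{-2}$, and the second expression tends to $0$ by dominated convergence. If $J=\{l\}$, then $P(t)\le(a_lt)^{-1}(1+a_it)^{-1}$, and the second expression is at most $2/a_l$, which is bounded. In both cases \eqref{small} holds.
\end{proof}

\begin{lem}\label{interior}
Let $I$ be nonempty and $\Lambda\ge1$. Consider the points $a\in\Sigma_I$ for which some measure $\nu$ satisfies
\[
\Lambda^{-1}\mu_a\le\nu\le\Lambda\mu_a,\qquad\int D_jf\ud\nu=0\quad\mbox{for all }j\in I.
\]
These points lie in a compact subset of $\Sigma_I$.
\end{lem}

\begin{proof}
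Otherwise a sequence of such points, with measures $\nu_k$, converges to some $\bar a\in\Sigma_J$ with $J\subsetneq I$. Along a subsequence, $\nu_k$ converges weakly to a measure $\bar\nu$ comparable to $\mu_{\bar a}$. The support of $\bar\nu$ is $L_J$, and $\int D_jf\ud\bar\nu=0$ for $j\in J$. Hence $K$ is not monotone on $L_J$. By nondegeneracy, Lemma \ref{sign} applies to any $j\in I\setminus J$. It gives $\int D_jf\ud\nu_k\ne0$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
\emph{Step 1: compactness.} For $0<t\le1$, let $\vp$ be a $\Gamma$-invariant solution of \eqref{main} with $K^t$ in place of $K$. By Theorem \ref{crit} there is a positive Hermitian form $Q$ such that
\[
\Big|\vp-(n+1)\log\frac{Q(z)}{|z|^2}\Big|\le C,
\]
with $C$ independent of $t$ and $\vp$. The same bound holds for each $\Gamma$-translate of $Q$, and hence for their average, which is diagonal. So $\vp-\phi_a$ has oscillation at most $2C$ for some $a\in\Sigma$.

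By the equation, $\Lambda^{-1}\mu_a\le\MA(\vp)\le\Lambda\mu_a$ with $\Lambda$ independent of $t$ and $\vp$. By \eqref{KW} and Lemma \ref{interior}, $a$ lies in a fixed compact subset of $\Sigma$. Thus $\vp$ has bounded oscillation, and (A6) bounds all its derivatives, uniformly in $t\in(0,1]$.

\emph{Step 2: expansion for small $t$.} Let $\mathcal Y$ be the space of $\Gamma$-invariant $C^{3,\alpha}$ functions modulo constants, and let $T_t:\mathcal Y\to\mathcal Y$ be the map of (A6) for the function $K^t$. By Step 1 the total degree of $\mathrm{Id}-T_t$ is independent of $t\in(0,1]$, so we may take $t$ small.

By (A7), the fixed points of $T_0$ in $\mathcal Y$ form the manifold $\mathcal Z=\{\phi_a:a\in\Sigma\}$. Let $\Delta_a$ be the complex Laplacian of $\omega_{\phi_a}$, and let $G_a=(-\Delta_a)^{-1}$ on $\mathcal Y$. Let $\Pi_a$ be the $L^2(\mu_a)$-orthogonal projection onto the first eigenspace in $\mathcal Y$. By (A7), this eigenspace is the tangent space of $\mathcal Z$ at $\phi_a$, and $\Pi_aG_a=\Pi_a$. Moreover, $\mathrm{Id}-sG_a$ is invertible on $\ker\Pi_a$, uniformly for $s\in[0,1]$ and $a$ in a compact set.

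Points near a compact part of $\mathcal Z$ can be written uniquely as $\phi_a+v$, with $v$ small and $\Pi_av=0$. Linearizing the equation that defines $T_t$, we find
\begin{equation}\label{expand}
(\mathrm{Id}-T_t)(\phi_a+v)=(\mathrm{Id}-G_a)v+tG_af+O(t^2+\|v\|^2).
\end{equation}
As $t\to0$, the fixed points of $T_t$ approach a compact subset of $\mathcal Z$, by Step 1. By \eqref{expand} they satisfy $\|v\|\le Ct$. So we can choose an open set $\Omega\Subset\Sigma$ containing the zeros of $F$ in $\Sigma$, and a large constant $R$, such that for small $t$ all these fixed points lie in
\[
\mathcal U=\{\phi_a+v:\ a\in\Omega,\ \Pi_av=0,\ \|v\|<Rt\}.
\]

\emph{Step 3: the degree.} Define a vector field $V$ on $\Sigma$ by $\mathrm d\phi_a(V(a))=\Pi_af$, and let $\Psi(a)=\int f\ud\mu_a$. Differentiating $\mu_a=e^{-\phi_a}\mu/\int e^{-\phi_a}\ud\mu$ shows that $-V$ is the gradient of $\Psi$ for the $L^2(\mu_a)$ metric on $\mathcal Z$. Differentiating the definition of $\mu_a$ as an image measure gives $\mathrm d\Psi=\sum_jF_j\ud a_j/a_j$. So $F$ is the gradient of $\Psi$ for the metric $\sum_j\mathrm da_j^2/a_j$. Consequently $V\ne0$ on $\partial\Omega$, and
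\[
\deg(V,\Omega,0)=\deg(-F,\Omega,0)=d(\{0,\dots,n\}).
\]

Let $\widetilde T_t(\phi_a+v)=\phi_{a-tV(a)}$. This map is compact, and on $\overline{\mathcal U}$
\[
(\mathrm{Id}-\widetilde T_t)(\phi_a+v)=v+t\Pi_af+O(t^2).
\]
For $s\in[0,1]$, consider $\mathrm{Id}-sT_t-(1-s)\widetilde T_t$. Its image under $\Pi_a$ is $t\Pi_af+O(t^2)$, which is nonzero when $a\in\partial\Omega$. Its image under $\mathrm{Id}-\Pi_a$ is
\[
(\mathrm{Id}-sG_a)v+st(\mathrm{Id}-\Pi_a)G_af+O(t^2),
\]
which is nonzero when $\|v\|=Rt$, if $R$ is fixed large and then $t$ is small. Hence $T_t$ and $\widetilde T_t$ have the same fixed point index on $\mathcal U$. The map $\widetilde T_t$ factors through $\Sigma$. By the commutativity property of the index, its index equals that of $a\mapsto a-tV(a)$ on $\Omega$, which is $\deg(V,\Omega,0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recursion}]
We may assume $|I|\ge2$. Let $a^*$ be the barycenter of $\Sigma_I$, and for $\tau>0$ set
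\[
F^\tau(a)=-F(a)+\tau(a-a^*),\qquad a\in\overline{\Sigma_I}.
\]
If $j\in I$ and $a_j=0$, then $F_j^\tau(a)<0$. So $F^\tau$ is homotopic to $a-a^*$ without zeros on the boundary, and its degree on $\Sigma_I$ is $1$.

For $J=I$ and for each $J\prec I$, choose an open set $\Omega_J\Subset\Sigma_J$ containing the zeros of $F$ in $\Sigma_J$. For $a\in\Sigma_I$, let $y_J(a)\in\Sigma_J$ be obtained by setting the coordinates outside $J$ to zero and renormalizing. Put
\[
U_J=\{a\in\Sigma_I:\ y_J(a)\in\Omega_J,\ a_j<\eta\mbox{ for }j\in I\setminus J\}.
\]
For small $\eta$ these sets are disjoint. By Lemma \ref{sign} and compactness, we may also assume that $F_j(a)<0$ whenever $a\in\overline{U_J}$, $j\in I\setminus J$ and $a_j>0$.

For small $\tau$, every zero of $F^\tau$ lies in one of the sets $U_J$. Indeed, suppose that a sequence of zeros converges, as $\tau\to0$, to $\bar a\in\Sigma_J$. Then $F(\bar a)=0$, so $K$ is not monotone on $L_J$. For $j\in I\setminus J$, we eventually have $F_j=\tau(a_j-a_j^*)<0$ along the sequence. By nondegeneracy and Lemma \ref{sign}, $\kappa_j<0$ on $L_J$. Thus $J=I$ or $J\prec I$, and $\bar a\in\Omega_J$.

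It remains to show that $F^\tau$ has degree $d(J)$ on $U_J$. This is clear for $J=I$. For $J\prec I$, use the coordinates
\[
\big(y,(a_j)_{j\in I\setminus J}\big)\in\Omega_J\times(0,\eta)^{I\setminus J},\qquad y=y_J(a).
\]
Split $F^\tau$ into the orthogonal projection of $(F_j^\tau)_{j\in J}$ onto the tangent space of $\Sigma_J$, and the components $F_j^\tau$ with $j\in I\setminus J$. These coordinates on source and target define the same orientation. For $\eta$ and $\tau$ small, the first part is uniformly close to $-F(y)$, which does not vanish on $\partial\Omega_J$. For $j\in I\setminus J$, the component $F_j^\tau$ is negative where $a_j=0$, and positive where $a_j=\eta$ once $\tau$ is small. So the linear homotopy to the product map
\[
\big(-F(y),\,(a_j-\eta/2)_{j\in I\setminus J}\big)
\]
has no zero on $\partial U_J$, and the degree is $d(J)$. Adding the degrees gives $1=d(I)+\sum_{J\prec I}d(J)$.
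\end{proof}

\begin{proof}[Proof of Corollary \ref{signs}]
The function $K$ is nondegenerate. If every $\kappa_j$ is positive, there are no chains and $\Ind(K)=1$.

Suppose that every $\kappa_j$ is negative. We show by induction that $d(I)=(-1)^{|I|-1}$. Assume this for all nonempty $J\subsetneq I$. Then $F$ has a zero in each such $\Sigma_J$, so $K$ is not monotone on $L_J$, and $J\prec I$. Proposition \ref{recursion} gives
\[
d(I)=1-\sum_{\emptyset\ne J\subsetneq I}(-1)^{|J|-1}=(-1)^{|I|-1}.
\]
Hence $\Ind(K)=(-1)^n$. In both cases Theorem \ref{exist} provides a solution.

Finally, split $\{0,\dots,n\}$ into nonempty sets $I_+$ and $I_-$. With $x_i=|z_i|^2/|z|^2$, put
\[
x=\sum_{i\in I_+}x_i,\qquad e_\pm=\sum_{i<l,\ i,l\in I_\pm}x_ix_l,\qquad K=2+x+e_+-e_-.
\]
Since $0\le e_\pm<1/2$, we have $K>0$ and
\[
\kappa_j=1-2e_++2e_->0\ \mbox{ for }j\in I_+,\qquad\kappa_j=-1-2e_++2e_-<0\ \mbox{ for }j\in I_-.
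\]
On the other hand, $D_jx_i=x_i(\delta_{ij}-x_j)$, and therefore
\[
\sum_{j\in I_+}D_jK=x(1-x)+2(1-x)e_++2xe_-.
\]
This function is nonnegative and not identically zero. By \eqref{KW}, there is no solution.
\end{proof}

\appendix

\section{Results from K\"ahler geometry and pluripotential theory}\label{app}

Here we state the known facts used above. Constants may depend on $(X,\omega)$.

\medskip\noindent\textbf{(A1)} (Chen \cite{Ch}; see \cite{BBGZ} for the energy.) Any $\vp_0,\vp_1\in\mathcal H$ are joined by a geodesic $\vp_t$ of class $C^1$ on $[0,1]\times X$. The function $(\tau,x)\mapsto\vp_{\operatorname{Re}\tau}(x)$ is $\omega$-plurisubharmonic, and $E(\vp_t)$ is affine in $t$. For bounded $\omega$-plurisubharmonic functions,
\[
E(\psi)-E(\vp)\le\int_X(\psi-\vp)\MA(\vp).
\]

\medskip\noindent\textbf{(A2)} (Berndtsson \cite{Be06}; see also \cite{Be09,BL}.) Let $U\subset\C$ be a domain, let $w$ be plurisubharmonic on $U\times B$, and let $\nu$ be a compactly supported measure in $B$. The logarithm of the norm of $h\mapsto\int h\ud\nu$, on the holomorphic functions in $L^2(B,e^{-w(\tau,\cdot)}\ud z)$, is subharmonic in $\tau$.

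\medskip\noindent\textbf{(A3)} (Tian \cite{Ti}.) There are $\beta,C>0$ such that $\int e^{-2\beta\vp}\ud\mu\le C$ for all $\vp\in\mathcal H$ with $\sup\vp=0$. If in addition $E(\vp)\ge-A$, then $\int e^{-p\vp}\ud\mu\le C(p,A)$ for every $p>0$; see \cite{BBEGZ}.

\medskip\noindent\textbf{(A4)} (Ko{\l}odziej \cite{Ko}.) If $\vp\in\mathcal H$, $\sup\vp=0$ and $\|\MA(\vp)/\mu\|_{L^2(\mu)}\le A$, then $|\vp|\le C(A)$.

\medskip\noindent\textbf{(A5)} (Darvas and Rubinstein \cite{DR}.) If $\Ric\omega=\omega$, the K-energy
\[
\mathcal M(\vp)=\int_X\log\frac{\MA(\vp)}{\mu}\,\MA(\vp)+\int_X\vp\,\MA(\vp)-E(\vp)
\]
satisfies $\mathcal M(\vp)\ge c\inf_\psi(-E(\psi))-C$ for some $c,C>0$. The infimum is over all $\psi$ with $\sup\psi=0$ and $\omega_\psi=g^*\omega_\vp$ for some $g\in\operatorname{Aut}_0(X)$.

\medskip\noindent\textbf{(A6)} (Yau \cite{Y}; Aubin \cite[Chapter 7]{Au98}.) For $v\in C^{3,\alpha}(X)$ there is a K\"ahler potential $T(v)\in C^{5,\alpha}(X)$, unique up to a constant, with
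\[
\MA(T(v))=\frac{Ke^{-\gamma v}\mu}{\int_XKe^{-\gamma v}\ud\mu}.
\]
The map $T$ is compact on $C^{3,\alpha}(X)/\R$, and smooth in $(v,\log K,\gamma)$. Its fixed points are the solutions of \eqref{main}, and the degree of \eqref{main} is that of $\mathrm{Id}-T$ on a large ball. A bound for the oscillation of a solution gives bounds for all its derivatives and a positive lower bound for $\omega_\vp$. These are uniform when $\gamma$ is bounded and $\log K$ is bounded in $C^\infty$.

\medskip\noindent\textbf{(A7)} (Bando and Mabuchi \cite{BaM}.) In the case \eqref{proj} with $K\equiv1$, the solutions of \eqref{main} are the functions $(n+1)\log(Q(z)/|z|^2)$, with $Q$ a positive Hermitian form. For the corresponding Fubini--Study metric, the first nonzero eigenvalue of minus the complex Laplacian is $1$. Its eigenfunctions are the quotients $Q'/Q$ of mean zero, with $Q'$ Hermitian.

\medskip
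We close with the proof of \eqref{KW}. For $g\in SL(n+1,\C)$, set
\[
g\cdot\vp=\vp\circ g+(n+1)\log\frac{|gz|^2}{|z|^2}.
\]
Then $\MA(g\cdot\vp)=g^*\MA(\vp)$ and $e^{-g\cdot\vp}\mu=g^*(e^{-\vp}\mu)$. The differential of $E$ is $\MA$, so $E(g\cdot\vp)-E(\vp)$ is independent of $\vp$. It therefore defines a homomorphism $SL(n+1,\C)\to\R$, which must vanish. A solution $\vp$ is a critical point of $E(\vp)+\log\int Ke^{-\vp}\ud\mu$. Hence $g\mapsto\int(K\circ g^{-1})e^{-\vp}\ud\mu$ is critical at the identity, and this is \eqref{KW}.

\end{document}
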